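\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1}}

\title[Anomalous Current Large Deviations of the KMP Process]{Anomalous Large Deviations of the Heat Current of the KMP Process in Dimension $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the large deviations of the total heat current of the Kipnis--Marchioro--Presutti process on the torus $\TT_N^d$, in equilibrium at temperature $\rho$ and on the diffusive time scale. Macroscopic fluctuation theory predicts the speed $N^d$. We show that, in every dimension $d\ge2$, the speed is instead $N^{(d+1)/2}\sqrt{\log N}$. For $d\ge3$ we prove a full large deviation principle, with the rate function $2\sqrt{\gamma_d|J|_1/\rho}$, where $\gamma_d=\max(2,\frac{d-1}2)$. For $d=2$ we prove upper and lower bounds of this form which differ by a constant factor.
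\end{abstract}

\maketitle
\tableofcontents

\section{Introduction \& Main Results}

In the Kipnis--Marchioro--Presutti (KMP) model of heat conduction \cite{KMP}, neighbouring sites repeatedly share their energy at random. The model is a standard test case for macroscopic fluctuation theory (MFT) \cite{BGL,MFT}, and many of the predictions made for it concern the heat current. Let $\mathsf J_N$ be the total current in a periodic system of side $N$ during a macroscopic time $T$, normalised as in \eqref{eq:JN} below. For large $T$, the prediction \cite{BD04,BD05,B05,B06} reads
\begin{equation}\label{eq:MFT}
\PP(\mathsf J_N\approx J)\approx\exp\big(-N^d\,T\,\Phi(J/T)\big).
\end{equation}
Here $\Phi(j)=|j|^2/2\rho^2$ for small $j$, while for larger $j$ the optimal energy profile is expected to become a travelling wave.

Heydecker \cite{Hey} recently showed that, for $d\ge2$, the large deviations of the energy profile at speed $N^d$ include discontinuous trajectories, on which the MFT action is not defined. This raises the question of whether the quantitative predictions of MFT survive and, if not, what replaces them.

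We answer this question for the current. In dimension $d\ge2$, even the speed in \eqref{eq:MFT} is wrong. A macroscopic current can be carried, at a much lower cost, by one pulse of energy which occupies a single site at a time. We identify the true speed for all $d\ge2$, and the exact rate function for all $d\ge3$.

\subsection{The KMP Process \& Its Current}

Each site of $\TT_N^d=(\ZZ/N\ZZ)^d$ carries an energy $\xi_x\ge0$. Every edge is written $(x,y)$ with $y=x+e_i$, and rings at the times of an independent Poisson process of rate $1$. At a ring we draw $U$ uniformly from $[0,1]$ and set
\[
(\xi_x,\xi_y)\leftarrow\big(U(\xi_x+\xi_y),\,(1-U)(\xi_x+\xi_y)\big).
\]
This moves the signed energy $(1-U)\xi_x-U\xi_y$ in the direction $e_i$. The initial energies are independent exponential variables of mean $\rho$, so that the process is stationary.

Fix $T>0$ and let $t_N=TN^2$. Let $Q_i$ be the total signed energy moved in the direction $e_i$, over all edges, up to time $t_N$. The macroscopic current is
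\begin{equation}\label{eq:JN}
\mathsf J_N:=N^{-d-1}(Q_1,\dots,Q_d)\in\RR^d .
\end{equation}

\subsection{Statement of Results}

Write $|J|_1=\sum_i|J_i|$, and set
\[
a_N:=N^{(d+1)/2}\sqrt{\log N},\qquad
\gamma_d:=\max\Big(2,\frac{d-1}2\Big),\qquad
I(J):=2\sqrt{\frac{\gamma_d|J|_1}{\rho}} .
\]

\begin{theorem}[Large deviation principle for the current]\label{thm:main}
Let $d\ge3$ and $\rho,T\in(0,\infty)$. For every open set $O\subset\RR^d$ and every closed set $F\subset\RR^d$,
\begin{align}
\liminf_{N\to\infty}\frac1{a_N}\log\PP(\mathsf J_N\in O)&\ge-\inf_OI,\label{eq:LB}\\
\limsup_{N\to\infty}\frac1{a_N}\log\PP(\mathsf J_N\in F)&\le-\inf_FI.\label{eq:UB}
\end{align}
\end{theorem}

\begin{theorem}[The speed in dimension two]\label{thm:two}
Let $d=2$ and $\rho,T\in(0,\infty)$. Then \eqref{eq:LB} holds, and \eqref{eq:UB} holds with $I(J)$ replaced by $\frac15\sqrt{|J|_1/\rho}$.
\end{theorem}

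Since $a_N\ll N^d$, every current has rate zero at the speed in \eqref{eq:MFT}. The true rate function is not convex, has a cusp at the origin, and does not depend on $T$. It is also not invariant under rotations: the lattice remains visible in the limit.

The current leaves no trace in the energy profile. By stationarity and Cram\'er's theorem, a macroscopic deviation of the profile at a given time has probability at most $e^{-cN^d}$. Conditionally on $\mathsf J_N$ lying in any given nonempty open set, the profile at that time therefore still converges to the constant $\rho$.

We do not determine the constant in dimension two. We expect Theorem \ref{thm:main} to hold there with $\gamma_2$ replaced by $3/2$.

\subsection{An Overview of the Proof}

A pulse of energy $\mathsf e$ costs $\mathsf e/\rho$ to create. If it makes $k$ steps, it carries the current $\mathsf ek$. We will see that each step costs $\gamma_d\log N$. Minimising
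\[
\mathsf e/\rho+\gamma_d\,k\log N\qquad\text{subject to}\qquad\mathsf ek=|J|_1N^{d+1}
\]
gives $a_NI(J)$. In dimension one we would have $a_N\gg N$, which is why this mechanism does not compete with \eqref{eq:MFT} there.

The cost of a step comes from the need to leave almost nothing behind. A pulse moving through the bulk must lose a fraction less than about $1/k$ at each step, which costs $\frac{d+1}2\log N$. Alternatively, it may run round a closed loop of length of order $N$, which we call a wire. It then collects its own losses on the next lap, and the cost falls to $\log N$. However, the wire must be insulated by suppressing the rings of all adjacent edges. This is affordable only if the pulse has speed at least about $N$, which costs a further $\log N$ per step. For $d\ge6$, the time available forces the higher speed $N^{(d-3)/2}$. These considerations give $\gamma_d$.

The main work is to show that nothing does better. By linearity, the current has the law of $\sum_x\xi_xZ_x$, where $Z$ is an independent averaging process with a tilt. The problem becomes that of estimating how high the maximum of $Z$ can climb. Our basic tool is the identity
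\begin{equation}\label{eq:identity}
\EE V^{-2}=\frac1{ab}\qquad\text{for $V$ uniform on $[a,b]$}.
\end{equation}
It makes products of the form $\prod_x(\Lambda-Z_x)^{-1}$ into martingales, up to small errors due to the tilt. We use such products in three ways.
\begin{enumerate}[label=(\roman*)]
\item With exponent $1$, they account for the cost of the energy of the pulse.
\item With exponent $\frac12$, they show that keeping sites near the record height has a cost per unit time.
\item With exponents that are close to $1$ ahead of the pulse and vanish behind it, they show that each new site must be raised to the record height at the full cost.
\end{enumerate}
The sites ahead of the pulse may already be near the record, as they are in a wire. In that case (ii) forces the pulse to move quickly, and we recover the missing cost from the Poisson clocks.

\subsection{Organisation of the Paper}

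Section \ref{sec:prelim} introduces the dual process and the estimates for a single ring. Section \ref{sec:lower} proves the lower bound for all $d\ge2$. Section \ref{sec:upper} proves the upper bound for $d\ge3$, and Section \ref{sec:two} treats $d=2$.

\subsection{Literature Review \& Discussion}

\subsubsection{Current Fluctuations}
The theory behind \eqref{eq:MFT} is due to Bodineau and Derrida \cite{BD04,BD05} and to Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim \cite{B05,B06}. The underlying large deviation principle was proved for the exclusion process in \cite{B07}. For the KMP model, travelling waves were observed numerically on the ring in \cite{HG} and in two dimensions in \cite{Tiz}. A rotational symmetry of the current statistics was derived from MFT, and tested on the two-dimensional model, in \cite{HPPG}. These simulations concern small systems and long times, whereas we let $N\to\infty$ at fixed $T$.

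Zarfaty and Meerson \cite{ZM} found, within one-dimensional MFT, that very large currents are carried by narrow pulses whose cost contains a logarithm. Our lower bound is a microscopic relative of their solution. A different breakdown of the standard scaling, for the current through a segment in the planar exclusion process, is studied in \cite{BDL,Qi}.

\subsubsection{Concentration of Energy}
The closest work is \cite{Hey}. The pathological trajectories there are built from concentrated, rapidly moving bumps, and this suggested the present problem. Our supermartingales may be viewed as microscopic versions of the estimate on $-\int\log u$ in that paper. Its results are lower bounds at speed $N^d$, and we do not use them. Current fluctuations caused by the temporary condensation of mass on one site are known for the zero-range process \cite{HRS}. The dominance of one large term is familiar for variables with stretched exponential tails \cite{Nag}.

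\subsubsection{Averaging Processes}
Without the tilt, our dual process is the opinion model which describes the hidden temperatures of the KMP process \cite{DFG}. The one-dimensional process in Section \ref{sec:two} is a random average process \cite{FF}, and we compare with it by the method of preserved cones of functions, as in \cite{CFG}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Multiplying all energies by a constant, we may assume that $\rho=1$. We write
\[
\gamma:=\gamma_d,\qquad L:=\log N,\qquad D_N:=a_N/L,\qquad\text{so that}\quad a_ND_N=N^{d+1}.
\]
Estimates are asserted for $N$ large, all other parameters being fixed. We put $q(a):=\min(a^2,1)$ and $\Sigma x:=x_1+\dots+x_d$. The sets $\{\Sigma x=i\}$, $i\in\ZZ/N\ZZ$, are called \emph{slices}. Every edge $(x,y)$ leads from one slice to the next.

We use two standard results. The first is the edge-isoperimetric inequality \cite{BL}: a set $A\subset\TT_N^{d'}$ with $|A|\le N^{d'}/2$ has at least $c_{d'}|A|^{1-1/d'}$ boundary edges. The second is the Mecke formula \cite[Theorem 4.4]{LP}. It states that the expectation of a nonnegative sum over ordered $k$-tuples of distinct points of a Poisson process is obtained by adding $k$ points to the process, taking the expectation, and integrating over these points against the intensity.

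\subsection{The Dual Process}
Let $Z(t)\in\RR^{\TT_N^d}$ start from $Z\equiv0$. When the edge $(x,y)$ rings, set
\begin{equation}\label{eq:dual}
V:=U(Z_x+1)+(1-U)Z_y,\qquad(Z_x,Z_y)\leftarrow(V-1,V).
\end{equation}
The update preserves order and commutes with adding a constant. It raises $\max_xZ_x$ by at most $1$. We call
\[
M_t:=\sup_{t'\le t}\max_xZ_x(t')
\]
the \emph{record}, write $\sigma(m)$ for the first time at which $M_t\ge m$, and let $(\cF_t)$ be the filtration of the rings and their variables $U$.

\begin{lemma}\label{lem:dual}
Start the KMP process from $\xi$. Then minus the sum of the components of the current up to time $t$ has the law of $\sum_x\xi_xZ_x(t)$, where $Z$ is independent of $\xi$.
\end{lemma}
\begin{proof}
If a ring takes $\xi$ to $\xi'$, then for any numbers $Z_x,Z_y$,
\[
-\big((1-U)\xi_x-U\xi_y\big)+\xi'_xZ_x+\xi'_yZ_y=\xi_x(V-1)+\xi_yV .
\]
Apply this to the rings from the last to the first. The law of the rings is invariant under time reversal.
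\end{proof}

For $J>0$, set
\[
p_N(J):=\PP\Big(\sum_x\xi_xZ_x(t_N)\ge JN^{d+1}\Big).
\]
Reflections of the torus change the signs of the components of $\mathsf J_N$ separately. Hence
\begin{equation}\label{eq:reduce}
\PP(|\mathsf J_N|_1\ge J)\le2^dp_N(J),
\end{equation}
and for the upper bounds it suffices to estimate $p_N(J)$.

\subsection{Estimates for a Single Ring}
Let $V$ be uniform between $a,b>0$, and put $\chi=|\log(a/b)|$. Direct integration gives
\begin{equation}\label{eq:sinh}
\EE\Big(\frac{\sqrt{ab}}V\Big)^w=\frac{\sinh((w-1)\chi/2)}{(w-1)\sinh(\chi/2)},
\end{equation}
extended by continuity to $w=1$ and to $\chi=0$. For $w=2$ this is \eqref{eq:identity}. For $0<w<2$, it is at most $\exp(-c_w\min(\chi,\chi^2))$ with $c_w>0$.

\begin{lemma}\label{lem:vertex}
For $\phi_1,\phi_2\in[0,1-\eps]$,
\[
\EE\big[a^{\phi_1}b^{\phi_2}V^{-\phi_1-\phi_2}\big]\le1+C_\eps\big(\sqrt{\phi_1}-\sqrt{\phi_2}\big)^2 .
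\]
\end{lemma}
\begin{proof}
We may assume that $a\le b$ and $w:=\phi_1+\phi_2>0$. Put $u=\phi_2-\phi_1$. Since $u^2/w\le2(\sqrt{\phi_1}-\sqrt{\phi_2})^2\le2$, it suffices to prove the bound $1+C_\eps u^2/w$.

By \eqref{eq:sinh} at the exponent $2-2\eps$ and Jensen's inequality, the expectation is at most $\exp(u\chi/2-cw\min(\chi,\chi^2))$, with $c=c(\eps)>0$. If $u\le2cw$, the exponent is at most $u^2/(16cw)$, and we are done. If $u>2cw$, write $V=(1-U)a+Ub$ and use $V\ge a$ and $V\ge Ub$. The expectation is then at most $\EE U^{-\phi_2}\le1+w/\eps\le1+C_\eps u^2/w$.
\end{proof}

\subsection{The Exponential Moment of the Current}
For $\Lambda\in(0,\infty]$, and as long as $M_t<\Lambda$, define
\[
\Theta_t:=\prod_x\big(1-Z_x(t)/\Lambda\big)^{-1}.
\]
Integrating out the exponential variables $\xi_x$, we find that for every event $A\subset\{M_{t_N}<\Lambda\}$ determined by $Z$,
\begin{equation}\label{eq:chernoff}
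\PP\Big(\sum_x\xi_xZ_x(t_N)\ge JN^{d+1};\,A\Big)\le e^{-Ja_ND_N/\Lambda}\,\EE[\Theta_{t_N};A].
\end{equation}
Let $\varrho_e$ be the mean of the factor by which $\Theta$ is multiplied when the edge $e$ rings. Let $\tilde\EE_e$ denote expectation for the law of $V$ biased by this factor.

\begin{lemma}\label{lem:theta}
Fix $\delta>0$, and suppose that $\max_xZ_x\le\Lambda-\delta D_N$. Then $\varrho_e\le2$ and
\[
\sum_e(\varrho_e-1)\le C_\delta L/N .
\]
Under $\tilde\EE_e$, the density of $V$ is at most $\Delta^{-1}+2/(\delta D_N)$, where $\Delta=|Z_x+1-Z_y|$ is the length of its range.
\end{lemma}
\begin{proof}
The case $\Lambda=\infty$ is trivial. Otherwise put $A_x=\Lambda-Z_x$. The factor is $A_xA_y/(\bar V^2-\frac14)$, where $\bar V=\Lambda-V+\frac12$ is uniform between $A_x-\frac12$ and $A_y+\frac12$. By \eqref{eq:identity},
\[
\varrho_e=1+\frac1{2A_x}-\frac1{2A_y}+O\big((\delta D_N)^{-2}\big).
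\]
The first-order terms cancel in the sum over edges, and $N^d/D_N^2=L/N$.

The biased density of $\Lambda-V$ is proportional to $1/(v(v+1))$ on an interval $[A,A+\Delta]$ with $A\ge\delta D_N-1$. Its ratio to its value at $A$ is at least $A^2/v^2$, which has integral $A\Delta/(A+\Delta)$. The density is therefore at most $\Delta^{-1}+A^{-1}$.
\end{proof}

In particular, $\Theta_te^{-C_\delta tL/N}$, stopped when $M_t$ exceeds $\Lambda-\delta D_N$, is a supermartingale. Since $t_NL/N=o(a_N)$,
\begin{equation}\label{eq:thetabound}
\EE[\Theta_{t_N};M_{t_N}\le\Lambda-\delta D_N]\le e^{o(a_N)} .
\end{equation}

\section{The Lower Bound: A Pulse in a Wire}\label{sec:lower}

We prove \eqref{eq:LB} for every $d\ge2$. Since $I$ is continuous, it suffices to consider neighbourhoods of points $J\neq0$ which are positive multiples of a primitive vector $v\in\ZZ^d$. By symmetry, we may assume that $v$ has nonnegative entries.

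\step{1. The Event.}
Choose a lattice path from $0$ to $Nv$, with steps among $e_1,\dots,e_d$, which stays within distance $d$ of the line $\RR v$. If two of its points differ by $Nw$ with $w\in\ZZ^d$, then $w$ lies within distance $2d/N$ of this line. For large $N$, this forces $w\in\ZZ v$. The path therefore projects to a simple cycle $\Gamma\subset\TT_N^d$ of length $|\Gamma|=N|v|_1$.

Let $\mathsf e=a_N\sqrt{\gamma|J|_1}$, and let $k$ be a multiple of $|\Gamma|$ with
\[
k\sim|J|_1N^{d+1}/\mathsf e=D_N\sqrt{|J|_1/\gamma}.
\]
Both $\mathsf e$ and $k$ are much larger than $N$. Put $\tau=\min(k/N,t_N)$, and let $\mathcal A$ be the following event.
\begin{enumerate}[label=(\alph*)]
\item The initial energy $S$ on $\Gamma$ lies in $[\mathsf e,\mathsf e+2|\Gamma|]$.
\item During $[0,\tau]$, the edges which touch $\Gamma$ ring exactly $k$ times in all. These rings occur on the successive edges of $\Gamma$, going round from the origin.
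\item Each of these rings has $U\le1/(NL)$.
\end{enumerate}
Requiring $\xi_0\in[\mathsf e,\mathsf e+1]$ and applying Markov's inequality to the other sites shows that (a) has probability at least $e^{-\mathsf e}/4$. Hence
\[
\PP(\mathcal A)\ge\frac{e^{-\mathsf e}}4\cdot e^{-2d|\Gamma|\tau}\frac{\tau^k}{k!}\cdot(NL)^{-k}.
\]
Now $|\Gamma|\tau=O(k)$ and $\log(k/\tau)\sim\max(1,\frac{d-3}2)L$. It follows that
\[
-\log\PP(\mathcal A)\le\mathsf e+(\gamma+o(1))kL=(I(J)+o(1))a_N .
\]

\step{2. The Current on $\mathcal A$.}
The energy on $\Gamma$ equals $S$ throughout $[0,\tau]$. After the first lap, each site of $\Gamma$ other than the one just reached holds at most $S/(NL)$. Every subsequent ring thus moves $(1-o(1))S$. Altogether, the $k$ rings contribute $(J+o(1))N^{d+1}$ to the current.

It remains to show that the other rings contribute $o(N^{d+1})$ in probability, conditionally on $\mathcal A$. During $[0,\tau]$, the process on the complement of $\Gamma$ is a stationary KMP process on that graph. The drift of its current across $(x,y)$ is $(\xi_x-\xi_y)/2$. In each direction these terms telescope, leaving $O(N)$ of them. The integrated drift is therefore $O(N\tau)=O(k)$ in $L^1$, while the martingale part has variance $O(N^dt_N)$.

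After time $\tau$ the drift telescopes completely. The configuration at time $\tau$ is dominated by an equilibrium configuration plus one of total energy $S$. The dynamics is linear and preserves order, so $\EE[\sum_x\xi_x(t)^2\mid\mathcal A]\le C(N^d+\mathsf e^2)$ for $t\ge\tau$. The variance of the remaining current is thus $O(N^{d+3}L)=o(N^{2d+2})$.

We conclude that $\mathsf J_N\to J$ in probability given $\mathcal A$, which proves \eqref{eq:LB}. \qed

\section{The Upper Bound in Dimension $d\ge3$}\label{sec:upper}

\subsection{Technical Inputs}
Fix $\eps\in(0,\frac1{10}]$, and set
\[
B_1:=D_N^{1-\eps},\qquad B_2:=D_N^{1-\eps/2},\qquad\bar M_t:=\max(M_t,B_2).
\]
A site is \emph{warm} at time $t$ if $Z_x(t)\ge\bar M_t-2B_1$. Let $W_i(t)$ be the number of warm sites in slice $i$. For $d\ge3$ and an integer $s\ge1$, put
\[
\cW_t:=\sum_i\min\big(W_i(t),s^d\big)^{\frac{d-2}{d-1}} .
\]
Note that $\cW_t$ is at least the number of slices which contain a warm site. The first input says that warm sites are costly to maintain. We include the case $d=2$ for later use.

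\begin{proposition}[Cost of warm sites]\label{prop:hold}
Let $d\ge2$ and $K>0$. There are events $\cG_N$ with $\PP(\cG_N^c)\le e^{-Ka_N}$ and a constant $C_K$, neither depending on $s$, such that the following holds on $\cG_N$ for large $N$.
\begin{enumerate}[label=(\roman*)]
\item If $d\ge3$, then $\int_0^{t_N}\cW_t\,dt\le C_Ka_N$.
\item If $d=2$, the total time in $[0,t_N]$ during which some site is warm is at most $C_Ka_N$.
\end{enumerate}
\end{proposition}

The second input gives the cost of raising the record by $n:=\lfloor N/2\rfloor$.

\begin{proposition}[Cost of raising the record]\label{prop:epoch}
Let $d\ge3$ and $\eta,\delta>0$, and put $\kappa=\eta a_N/t_N$. If $s$ is large enough, the following holds for large $N$. Let $\Lambda\in(0,\infty]$, and let $m\ge B_2$ be an integer with $m+n+1\le\Lambda-\delta D_N$. Write $\sigma=\sigma(m)$ and $\sigma'=\sigma(m+n)$. Then
\[
\EE\Big[\frac{\Theta_{\sigma'}}{\Theta_\sigma}\exp\Big(-\int_\sigma^{\sigma'}(\eta\cW_t+\kappa)\,dt\Big)1(\sigma'\le t_N)\,\Big|\,\cF_\sigma\Big]\le N^{-(1-6\eps)\gamma n}.
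\]
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $J,K,\delta>0$, and put $\gamma'=(1-6\eps)\gamma$. Choose $\eta$ with $\eta(C_K+1)\le\eps$, and then choose $s$ by Proposition \ref{prop:epoch}. On $\cG_N$,
\[
\int_0^{t_N}(\eta\cW_t+\kappa)\,dt\le\eps a_N .
\]
Let $z\ge0$, and let $\Lambda$ be either $(z+2\delta)D_N$ or $\infty$. Apply Proposition \ref{prop:epoch} successively with $m=\lceil B_2\rceil+jn$, $j=0,1,\dots$, for as long as $m+n\le zD_N$. Before the first of these intervals and after the last, use the supermartingale which gave \eqref{eq:thetabound}. Since $B_2+n=o(D_N)$, we obtain
\begin{equation}\label{eq:joint}
\EE\big[\Theta_{t_N};\,\cG_N,\ zD_N\le M_{t_N}\le\Lambda-\delta D_N\big]\le e^{-(\gamma'z-\eps-o(1))a_N}.
\end{equation}

Choose $\bar z\in\delta\ZZ$ with $\gamma'\bar z\ge K+\eps$. With $\Lambda=\infty$, \eqref{eq:joint} shows that
\[
\PP(\cG_N,\,M_{t_N}\ge\bar zD_N)\le e^{-(K-o(1))a_N}.
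\]
Divide the remaining values of $M_{t_N}/D_N$ into finitely many intervals $[z,z+\delta)$. On each of them, combine \eqref{eq:chernoff} and \eqref{eq:joint} with $\Lambda=(z+2\delta)D_N$. Since
\[
\frac J{z+2\delta}+\gamma'z\ge2\sqrt{\gamma'J}-2\gamma'\delta,
\]
we find
\[
\limsup_N\frac1{a_N}\log p_N(J)\le-\min\big(K,\ 2\sqrt{\gamma'J}-2\gamma'\delta-\eps\big).
\]
Let $K\to\infty$ and $\delta,\eps\to0$. By \eqref{eq:reduce}, applied with $J=\inf_F|\cdot|_1$, this gives \eqref{eq:UB}. \qed

\subsection{Proof of Proposition \ref{prop:hold}}
We need the following estimate of capacity type. Here $\nabla_eY$ is the increment of $Y$ along the edge $e$.

\begin{lemma}\label{lem:cap}
Let $d'\ge2$, $\lambda>0$ and $Y:\TT_N^{d'}\to[0,\infty)$. Suppose that at most half of the sites have $Y>\lambda L$, and that $W\ge1$ sites have $Y\ge2\lambda L$. Then, for large $N$,
\[
\sum_eq(\nabla_eY)\ge\min\big(c(d')W^{1-1/d'},\ c(d',\lambda)L\big).
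\]
\end{lemma}
\begin{proof}
Put $j_*=\lfloor\lambda L\rfloor-1$ and $A_j=\{Y>\lambda L+j\}$, so that $|A_{j_*}|\ge W$. For $0\le j<j_*$, let $Y_j=\min(1,(Y-\lambda L-j)_+)$. The isoperimetric inequality, applied to the level sets of $Y_j$, gives
\[
\sum_e|\nabla_eY_j|\ge c_{d'}|A_{j+1}|^{1-1/d'}.
\]
If at least $\frac12c_{d'}W^{1-1/d'}$ edges have $|\nabla_eY|>1$, we are done. Otherwise, the edges with $|\nabla_eY|\le1$ contribute at least $\frac12c_{d'}|A_{j+1}|^{1/2}$ to this sum. At most $2d'|A_j|$ edges contribute, so by Cauchy--Schwarz,
\[
\sum_{e:|\nabla_eY|\le1}(\nabla_eY_j)^2\ge c\,|A_{j+1}|/|A_j| .
\]
Sum over $j$, using $\sum_j(\nabla_eY_j)^2\le(\nabla_eY)^2$. By the inequality of arithmetic and geometric means, the result is at least $cj_*N^{-d'/j_*}\ge c(d',\lambda)L$.
\end{proof}

Let $g$ be smooth, concave and nondecreasing, with $g(\beta)=\beta$ for $\beta\le B_2/2$, with $g$ constant for $\beta\ge B_2$, and with $|g''|\le C/B_2$. Define
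\[
\beta_x:=\bar M_t+B_1-Z_x\ge B_1,\qquad Y_x:=\log\frac{g(B_2)}{g(\beta_x)}\ge0,\qquad\cD:=\sum_eq(\nabla_eY).
\]
Initially $Y\equiv0$. On $[B_1/2,\infty)$, the function $p=(\log g)'$ satisfies $|p|\le C/B_1$ and $|p'|\le C/B_1^2$.

We estimate the effect of a ring on $\exp(\frac12\sum_xY_x)$. An increase of $\bar M$ only lowers this quantity, so we may keep $\bar M$ fixed. The new values of $\beta_x,\beta_y$ are then $\bar V+\frac12,\bar V-\frac12$, where $\bar V$ is uniform between $\beta_x-\frac12$ and $\beta_y+\frac12$. The quantity is multiplied by
\[
\big(1+O(B_1^{-2})\big)\sqrt{g(\beta_x)g(\beta_y)}\,\big/\,g(\bar V).
\]
By concavity, $g(\bar V)$ dominates a uniform variable between $g(\beta_x-\frac12)$ and $g(\beta_y+\frac12)$. Using \eqref{eq:sinh} with $w=1$, the mean of the factor is at most
\[
1+\tfrac14\big(p(\beta_x)-p(\beta_y)\big)-c\,q(\nabla_eY)+CB_1^{-2}.
\]
The terms in $p$ cancel in the sum over edges. Hence
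\[
\exp\Big(\frac12\sum_xY_x(t)+c\int_0^t\cD\,dt'-CN^dB_1^{-2}t\Big)
\]
is a supermartingale. Moreover $N^dB_1^{-2}t_N=TNLD_N^{2\eps}=o(a_N)$. By the maximal inequality, the event
\[
\cG_N:=\Big\{\frac12\sum_xY_x(t)+c\int_0^t\cD\,dt'\le(K+1)a_N\ \text{ for all }t\le t_N\Big\}
\]
satisfies $\PP(\cG_N^c)\le e^{-Ka_N}$.

Take $\lambda=\eps/3$. A warm site has $Y_x\ge\log(B_2/6B_1)\ge2\lambda L$. On $\cG_N$, at most $O(D_N)$ sites have $Y_x>\lambda L$. If $d=2$, then $D_N=o(N^2)$, and Lemma \ref{lem:cap} gives $\cD\ge c$ whenever a warm site exists. This proves (ii).

If $d\ge3$, then $D_N=o(N^{d-1})$, and we can apply Lemma \ref{lem:cap} in each slice. The first $d-1$ coordinates identify a slice with $\TT_N^{d-1}$. Neighbours in this torus are joined by two edges of $\TT_N^d$, each edge is used a bounded number of times, and $q(a+b)\le2q(a)+2q(b)$. For fixed $s$ and large $N$, we obtain $\cD\ge c(d)\cW_t$. This proves (i). \qed

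\subsection{Proof of Proposition \ref{prop:epoch}}
Lift $Z$ periodically to the cylinder
\[
\ZZ^d/\{Nv:v\in\ZZ^d,\ \Sigma v=0\},
\]
whose slices are indexed by $\ZZ$. Put $h_x:=Z_x-\Sigma x$. In these variables the tilt disappears: a ring replaces both $h_x$ and $h_y$ by one value, uniform between them.

For integers $\ell,i$, let $\tau(\ell,i)$ be the first time at which some site with $\Sigma x\ge i$ has $h_x\ge\ell$. At this time the record is at least $\ell+i$. If $\ell+i>0$, the site in question lies in slice $i$.

Let $R=\lfloor L\rfloor$. A \emph{block} is a union of $R$ consecutive slices. Steps 1 and 2 are deterministic, and take place on the event $\{\sigma'\le t_N\}$. We will use that $M_\sigma\le m+1$, that $M_{\sigma'}\le m+n+1$, and that $B_1\ge n$.

\step{1. Selection of Blocks.}
At time $\sigma'$ some site has $Z_x\ge m+n$. Lift it to a slice $i_0\in[0,N)$, and put $\ell_0=m+n-i_0$, so that $\tau(\ell_0,i_0)\le\sigma'$.

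We now work backwards in time. Let $i_j=i_0-jR$, and let block $j$ consist of the slices $i_{j+1}<i\le i_j$. Given $\ell_j$, put $\tau_j=\tau(\ell_j,i_j)$. Call block $j$ \emph{good} if
\[
\tau(\ell_j+R^2,i_{j+1})>\tau_j,
\]
and set $\ell_{j+1}=\ell_j$ in that case. Otherwise set $\ell_{j+1}=\ell_j+R^2$. In both cases $\tau_{j+1}\le\tau_j$. We stop once $\lfloor(1-\eps)n/R\rfloor$ good blocks have been found.

The quantity $\ell_j+i_j$ starts at $m+n$. It falls by $R$ at a good block and rises by $R^2-R$ at any other block. It is also bounded by $M_{\sigma'}$. Hence there are only $O(n/R^2)$ blocks which are not good, and throughout the construction
\begin{equation}\label{eq:range}
m+\eps n\le\ell_j+i_j\le m+n+1 .
\end{equation}
In particular $\tau_j>\sigma$. The blocks occupy fewer than $N$ consecutive slices, so they are disjoint on the torus.

\step{2. Paths \& Types.}
Let block $j$ be good. Start at time $\tau_j$ from a site of slice $i_j$ with $h_x\ge\ell_j$, and trace its ancestry backwards: at each ring involving the current site, pass to the endpoint which had the larger value of $h$ before the ring. Along this path $h\ge\ell_j$. Keep the part which follows its last visit to slice $i_{j+1}$.

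We obtain a nearest-neighbour path of $k\ge R$ steps. It starts in slice $i_{j+1}$, then stays in the block, and ends in slice $i_j$. Its steps occur at rings of the corresponding edges, at times
\[
\tau_{j+1}<r^1<\dots<r^k=\tau_j .
\]
The time intervals $[r^1,r^k]$ of different good blocks are disjoint.

Call the block \emph{fresh} if it contains no warm site at some time in $[\sigma,r^1)$, and \emph{preheated} otherwise. For a fresh block, let $u$ be the first time from $\sigma$ onwards at which it contains no warm site, and put $B=B_1$. For a preheated block, put $u=\sigma$ and $B=\eps n$. For sites in the block, define
\[
\beta_x:=\ell_j+2R^2-h_x .
\]
By \eqref{eq:range}, $\beta_x\ge m+\eps n+1-Z_x$. Thus $\beta_x\ge\eps n$ at time $\sigma$. Also, during $[\sigma,\sigma']$, a site which is not warm has $\beta_x\ge2B_1-n\ge B_1$. Together with the definition of a good block, this gives the following properties.
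\begin{enumerate}[label=(\alph*)]
\item We have $u<r^1$, and $\beta_x\ge B$ throughout the block at time $u$.
\item During $[u,r^k]$, every site of the block has $\beta_x>0$, and is warm if $\beta_x<B$.
\item Each site entered by the path has $\beta_x\le2R^2$ immediately after the entry.
\end{enumerate}

Discard the $\lceil\eps n/R\rceil$ preheated blocks which are crossed last, or all preheated blocks if there are fewer. Each discarded block contains a warm site from time $\sigma$ until its own crossing begins. The remaining blocks therefore have a further property.
\begin{enumerate}[label=(\alph*),resume]
\item If the block is preheated, then $\cW_t\ge\eps n/R$ during $[r^1,r^k]$.
\end{enumerate}
We retain exactly $G:=\lfloor(1-2\eps)n/R\rfloor-2$ of the remaining good blocks.

An \emph{itinerary} records the position of a block, its level $\ell$, its type (fresh or preheated), the path, and the times $r^1,\dots,r^k$. It determines $\beta$, $B$ and the stopping time $u$. A $G$-tuple of itineraries is \emph{admissible} if its blocks are disjoint on the torus and its time intervals are disjoint. It is \emph{realised} if the listed rings occur by time $\sigma'\le t_N$ and (a)--(d) hold for each itinerary. We have shown that, on $\{\sigma'\le t_N\}$, some admissible tuple is realised.

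\step{3. A Supermartingale for Fixed Itineraries.}
Condition on $\cF_\sigma$ and fix an admissible tuple. In preparation for the Mecke formula, add its rings to the Poisson process, with independent variables $U$.

Consider one of the blocks. Let $y_i$ be the site at which the path first enters slice $i$, and let $r_i$ be the time of this entry. Let $\mathcal I$ be the set of slices obtained by removing $s+2$ slices from each end of the block. For $x$ in the block, set
\[
\phi_x(t):=(1-\eps)\,1(u\le t<r_{\Sigma x})\,\max_{i\in\mathcal I}\Big(1-\frac{\operatorname{dist}(x,y_i)}s\Big)_+^2,
\]
where $\operatorname{dist}$ is the graph distance. Every edge which touches the support of $\phi$ lies inside the block. Summing over the sites of all $G$ blocks, define
\[
\Psi_t:=\sum_x\phi_x(t)\log\frac B{\beta_x(t)\wedge B}\ge0 .
\]
We send the process $\Theta_te^{\Psi_t}$ to zero as soon as one of the adapted conditions (a)--(c) fails, and stop it at $\sigma'\wedge t_N$.

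First consider the changes in the weights. By (a), switching on the weights at time $u$ does not change $\Psi$. By (c), switching off the weights of a slice $i\in\mathcal I$, just after the ring at time $r_i$, lowers $\Psi$ by at least $(1-\eps)\log(B/2R^2)$. Switching off any other slice does not raise $\Psi$.

Next consider a ring of an edge $e=(x,y)$, with the weights held fixed. It leaves $\Psi$ unchanged unless $e$ has an endpoint of positive weight and an endpoint with $\beta<B$. Call such edges \emph{active}. For an active edge, let $a\le b$ be the values of $\beta$ at its endpoints, so that $a<B$. We may assume that $a<b$, since otherwise nothing changes. By Lemma \ref{lem:theta}, the $\tilde\EE_e$-density of the new value of $\beta$ on $[a,b\wedge B]$ is at most
\[
\frac1{b\wedge B-a}\Big(1+\frac{2B}{\delta D_N}\Big)=\frac{1+o(1)}{b\wedge B-a}.
\]
The factor $e^{\Delta\Psi}$ is a nonincreasing function of the new value, and is constant beyond $b\wedge B$. Its $\tilde\EE_e$-mean is therefore at most $1+o(1)$ times its mean under the uniform law on $[a,b\wedge B]$. Lemma \ref{lem:vertex} gives
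\begin{equation}\label{eq:active}
\tilde\EE_e\,e^{\Delta\Psi}\le1+C_\eps\big(\sqrt{\phi_x}-\sqrt{\phi_y}\big)^2+o(1).
\end{equation}
In particular, each added ring multiplies $\Theta e^\Psi$ by at most a constant $C_0=C_0(\eps)$ in mean.

For the Poisson rings, we sum \eqref{eq:active} over the active edges. The function $\sqrt\phi$ is $1/s$-Lipschitz, except between the furthest slice reached by a path and the next slice. At any time, at most one block is being crossed. Each slice has at most $Cs^d$ sites within distance $s+1$ of the points $y_i$. Thus there are at most $Cs^d$ exceptional active edges. By (b), every active edge has a warm endpoint, so the total number of active edges is at most
\[
C\sum_i\min(W_i,s^d)\le Cs^{d/(d-1)}\cW_t\le Cs^{3/2}\cW_t .
\]
Using Lemma \ref{lem:theta} once more, the relative drift of $\Theta e^\Psi$ satisfies
\begin{align*}
\sum_e\big(\varrho_e\tilde\EE_ee^{\Delta\Psi}-1\big)
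&\le C_\delta L/N+C_\eps s^d+\big(C_\eps s^{-1/2}+o(1)\big)\cW_t\\
&\le\tfrac12(\eta\cW_t+\kappa).
\end{align*}
For the last inequality, we first choose $s$ large and then $N$ large. Here we use that
\[
\kappa=\eta T^{-1}N^{(d-3)/2}\sqrt L\to\infty .
\]

It follows that
\[
\Theta_t\exp\Big(\Psi_t-\frac12\int_\sigma^t(\eta\cW+\kappa)\Big)
\]
becomes a supermartingale if we divide it by $C_0$ at each added ring, and multiply it by $(B/2R^2)^{1-\eps}$ at each time $r_i$, $i\in\mathcal I$.

We have so far used half of the integral in the statement of the proposition. On the event that the tuple is realised, (d) shows that the other half is at least the sum of $\hat\kappa\,(r^k-r^1)$ over the blocks, where
\[
\hat\kappa:=\begin{cases}\kappa/2&\text{for a fresh block},\\ \frac12\max(\kappa,\eta\eps n/R)&\text{for a preheated block}.\end{cases}
\]
By optional stopping, with the rings of the tuple added,
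\begin{equation}\label{eq:fixed}
\EE\Big[\frac{\Theta_{\sigma'}}{\Theta_\sigma}e^{-\int_\sigma^{\sigma'}(\eta\cW+\kappa)}1(\text{realised})\,\Big|\,\cF_\sigma\Big]
\le\prod_{\text{blocks}}C_0^k\,e^{-\hat\kappa(r^k-r^1)}\Big(\frac{2R^2}B\Big)^{(1-\eps)(R-2s-4)} .
\end{equation}

\step{4. Summation over Itineraries.}
By the strong Markov property at $\sigma$ and the Mecke formula, the expectation in the proposition is at most the integral of the right side of \eqref{eq:fixed} over all admissible tuples. We drop the admissibility constraints, so that the integral factorises over the blocks.

The position and level of a block, the first site of its path, and the time $r^1\le t_N$ contribute at most $N^C$, with $C=C(d)$. Each step has $2d$ possible directions. Each of the $k-1$ waiting times contributes $1/\hat\kappa$. Since $\hat\kappa\to\infty$, the contribution of one block of a given type is at most
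\[
N^C\Big(\frac{2R^2}B\Big)^{(1-\eps)(R-2s-4)}\sum_{k\ge R}\frac{(2dC_0)^k}{\hat\kappa^{k-1}}
\le\big(B^{1-\eps}\hat\kappa\big)^{-R}N^{o(R)} .
\]
For a fresh block,
\[
B^{1-\eps}\hat\kappa\ge N^{(1-\eps)^2(d+1)/2-o(1)},
\]
and $(d+1)/2\ge\gamma$ because $d\ge3$. For a preheated block,
\[
B^{1-\eps}\hat\kappa\ge N^{1-\eps+\max(1,(d-3)/2)-o(1)}=N^{\gamma-\eps-o(1)}.
\]
Summed over both types, the contribution of a block is therefore at most $N^{-(1-3\eps)\gamma R}$. Raising this to the power $G$ proves the proposition. \qed

\section{The Upper Bound in Dimension $d=2$}\label{sec:two}

For $d=2$ we have $t_N\gg a_N$, so the error of order one per unit time in Step 3 above is no longer negligible. Moreover, the slices are one-dimensional, and Lemma \ref{lem:cap} does not apply to them. We use a comparison with a one-dimensional process instead, which loses a constant factor.

\begin{lemma}\label{lem:flat}
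Let $d=2$. For $t\le NL^3$ and large $N$,
\[
\PP\big(Z_0(t)\ge4N-3\big)\le e^{-NL/4+L}.
\]
\end{lemma}
\begin{proof}
\step{1. Convex Comparison.}
Start the KMP process from one unit of energy at the origin. Let $\mu_i$ be the energy in slice $i$, and let $X$ be minus the sum of the components of the current. By Lemma \ref{lem:dual}, $X_t$ has the law of $Z_0(t)$. A ring of an edge $(x,y)$ from slice $i$ to slice $i+1$ changes $w=(\mu,X)$ by
\[
\big((1-U)\xi_x-U\xi_y\big)v_i,\qquad v_i:=(\delta_{i+1}-\delta_i,\,-1).
\]
Let $F$ be convex, and put $f_i(a)=F(w+av_i)-F(w)$. For $a,b\ge0$, convexity gives
\[
f_i(a-b)\le f_i(a)+f_i(-b),\qquad f_i(\pm a)+f_i(\pm b)\le f_i(\pm(a+b)).
\]
The generator applied to $F(w)$ is therefore at most
\[
2\sum_i\EE\big[f_i((1-U)\mu_i)+f_i(-U\mu_{i+1})\big].
\]
This is the generator of the Markov process $(\hat\mu,\hat X)$ in which each slice sends a uniform fraction of its energy to each neighbouring slice at rate $2$. Its updates are linear, so its semigroup preserves convexity. Duhamel's formula gives $\EE e^{\lambda X_t}\le\EE e^{\lambda\hat X_t}$.

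As in Lemma \ref{lem:dual}, $\hat X_t$ has the law of $\zeta_0(t)$. Here $\zeta$ starts from zero on $\ZZ/N\ZZ$ and, at rate $2$ for each $i$ and each sign,
\[
\zeta_i\leftarrow U\zeta_i+(1-U)(\zeta_{i\pm1}\mp1).
\]
These updates preserve the inequalities $\zeta_{i+1}\le\zeta_i+1$.

\step{2. The Record in One Dimension.}
Let $\hat M$ be the record of $\zeta$. Put $r=N^{2/3}$ and $\beta_i=\hat M+r-\zeta_i$, and consider $\prod_i(r/\beta_i)^{1/2}$. Write $a=\beta_i$ and $b=\beta_{i+1}$, so that $b+1-a\ge0$. With $\hat M$ held fixed, the two updates between $i$ and $i+1$ contribute to the relative drift twice the quantity
\[
\frac{2\sqrt b}{\sqrt b+\sqrt{a-1}}+\frac{2\sqrt a}{\sqrt a+\sqrt{b+1}}-2
=\frac{2\big(\sqrt{ab}-\sqrt{(a-1)(b+1)}\big)}{(\sqrt b+\sqrt{a-1})(\sqrt a+\sqrt{b+1})}
\le\frac{2(b+1-a)}{ab}.
\]
After telescoping, the total relative drift is at most $4N/r^2$.

Suppose that an update at $i$ raises $\hat M$ by $\theta$. With the new value of $\hat M$, we have $\beta_{i-j}\le r+j$ for $0\le j<N$. Raising $\hat M$ thus multiplies the product by at most
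\[
\exp\Big(-\frac\theta2\sum_{j=0}^{N-1}\frac1{r+j}\Big)\le e^{-\theta L/6}.
\]
Hence $e^{L\hat M_t/6-4Nt/r^2}\prod_i(r/\beta_i)^{1/2}$ is a supermartingale. At any time when the record rises, all $\beta_i\le2N$. By optional stopping, for $t\le NL^3$ and $m>0$,
\[
\PP(\hat M_t\ge m)\le e^{-Lm/6+4Nt/r^2}(2N/r)^{N/2}\le e^{-L(m-2N)/6}.
\]
It follows that $\EE e^{L\zeta_0(t)/8}\le4e^{NL/4}$. Step 1 and Markov's inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The lower bound was proved in Section \ref{sec:lower}. For the upper bound, take $\eps=\frac1{10}$, fix $K,z>0$, and put $m_j=\lceil B_2\rceil+4jN$. Stage $j$ is the time interval $(\sigma(m_j),\sigma(m_{j+1})]$. Call it \emph{quick} if it ends by time $t_N$ and contains a ring time $u$ such that
\[
\max_xZ_x(u-)\le m_j+1\qquad\text{and}\qquad\sigma(m_{j+1})-u\le NL^3 .
\]

Suppose that stage $j$ is quick. Each ring raises the maximum by at most $1$, and the updates preserve order. Therefore the process started from zero, and driven by the rings strictly between $u$ and $\sigma(m_{j+1})$, ends with a maximum of at least $4N-3$. Apply the Mecke formula to the two rings at the ends, take a union bound over sites, and use Lemma \ref{lem:flat}. This gives
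\[
\PP\big(\text{stage $j$ is quick}\mid\cF_{\sigma(m_j)}\big)\le N^Ce^{-NL/4}\le e^{-NL/5}.
\]

Suppose instead that stage $j$ ends by time $t_N$ and is not quick. Let $u$ be its last ring time with $\max_xZ_x(u-)\le m_j+1$. From $u$ until the end of the stage, the maximum is within $4N\le2B_1$ of the record. Some site is therefore warm during a period longer than $NL^3$. By Proposition \ref{prop:hold}(ii), on $\cG_N$ there are at most $C_Ka_N/(NL^3)=o(D_N/N)$ such stages.

If $M_{t_N}\ge zD_N$, then $(1-o(1))zD_N/4N$ stages are completed. On $\cG_N$, all but a vanishing fraction of them are quick. Summing over the possible sets of quick stages and conditioning successively, we get
\[
\PP(\cG_N,\,M_{t_N}\ge zD_N)\le e^{-(z/20-o(1))a_N}.
\]
On $\{M_{t_N}<zD_N\}$, use \eqref{eq:chernoff} and \eqref{eq:thetabound} with $\Lambda=(z+\delta)D_N$. Altogether,
\[
\limsup_N\frac1{a_N}\log p_N(J)\le-\min\Big(K,\frac z{20},\frac J{z+\delta}\Big).
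\]
Take $z=\sqrt{20J}$, and let $K\to\infty$ and $\delta\to0$. Since $\sqrt{20}<5$, the theorem follows from \eqref{eq:reduce}.
\end{proof}

\end{document}
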